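\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\bg{\operatorname{beg}}
\def\ed{\operatorname{end}}
\def\gen{\operatorname{gen}}
\def\reg{\operatorname{reg}}
\def\Tor{\operatorname{Tor}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\hdeg{\operatorname{hdeg}}
\def\bdeg{\operatorname{bdeg}}
\def\dept{\operatorname{depth}}
\def\mm{{\mathfrak m}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\af{{\mathfrak a}}

\begin{document}

\title{Fibonacci bounds for the Castelnuovo--Mumford regularity\\ of canonical and deficiency modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $I$ be a homogeneous ideal of regularity $r\ge2$ in a polynomial ring $R$ in $n$ variables. We show that the $i$-th deficiency module of $R/I$ has regularity less than $(3r^{n-i})^{f_i}+i$, where $f_i$ is the $i$-th Fibonacci number. For $i=1,2$ and $n\ge 4$ we find the exact order of growth, namely $r^{n-2}$. The main step lowers the exponent $2^{n-2}$ in the classical regularity bound for ideals and modules to $f_{n-1}$. Examples show that in these bounds $f_i$ cannot be replaced by a sequence growing more slowly than $3^{i/3}$.
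\end{abstract}

\section*{Introduction}

Fix an infinite field $k$ and give $R=k[x_1,\dots,x_n]$ the standard grading. To a finitely generated graded $R$-module $M$ of dimension $d$ one attaches the modules $K^i(M)=\Ext_R^{n-i}(M,R)(-n)$. These are the canonical module ($i=d$) and the deficiency modules ($i<d$) of $M$. They are dual to the local cohomology of $M$, so their regularity limits how far into negative degrees this cohomology can behave irregularly.

Let $S=R/I$ and $r=\reg(I)$. Hoa and Hyry (\cite{HH}, Theorem 14) proved that
$$\reg(K^1(S))<4r^{n-1}-4r^{n-2},\qquad \reg(K^i(S))<(2r)^{n\cdots(n+i-1)2^{i(i-1)/2}}\quad(i\ge2).$$
Brodmann, Jahangiri and Linh \cite{BJL} obtained bounds of this kind for modules. The best general estimate that we know is due to Chardin, Ha and Hoa (\cite{CHH}, Theorem 3.5). Put $\bar r=\reg(M/H^0_\mm(M))$, and let $P_M$ be the Hilbert polynomial of $M$. For $2\le i\le d$ their result reads
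\begin{equation}\label{ECHH}
\reg(K^i(M))\le \Big[\max\big\{\tbinom{d-1}{d-i},\tbinom{d-1}{d-i+1}\big\}\,P_M(\bar r)\Big]^{2^{d-2}}+i-\bar r+1 .
\end{equation}
For $S$ this has order $r^{(n-1)2^{d-2}}$, and their bound for $K^1(S)$ has order $r^{n-1}$.

The power of $2$ in (\ref{ECHH}) comes from the general bound for the regularity in terms of a presentation. For an ideal generated in degrees at most $\delta$ this is the bound $(2\delta)^{2^{n-2}}$ of Galligo, Giusti, and Caviglia and Sbarra \cite{CS}. Chardin, Fall and Nagel extended it to modules and sharpened it to $(3\delta^3)^{2^{n-4}}$ for $n\ge4$ (\cite{CFN}, Theorem 3.5 and Example 3.6; see \cite{CD} for further refinements). For the related problem of bounding the degrees of first syzygies, the smallest exponent we are aware of is that of Lazard \cite{La}, which has order $(\sqrt3)^n$.

In Section \ref{B} we replace these exponents by the Fibonacci numbers
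$$f_1=f_2=1,\qquad f_{j+2}=f_{j+1}+f_j,$$
which grow like $(1.618\ldots)^j$. For ideals, Theorem \ref{B1} gives $\reg(I)\le(3\delta)^{f_{n-1}}$ in every characteristic.

Section \ref{C} contains the main result, Theorem \ref{C1}, which bounds $\reg(K^i(M))$ for an arbitrary module. It lowers the exponent $2^{d-2}$ in (\ref{ECHH}) to $f_{\min\{i,d-1\}}$ (Corollary \ref{C4}). For rings it takes the following form.

\medskip
\noindent{\bf Corollary \ref{C3}.} {\it Let $n\ge3$, let $I\subset R$ be a homogeneous ideal with $r=\reg(I)\ge2$, and let $S=R/I$. Then
$$\reg(K^i(S))<\begin{cases}3r^{n-2}&\text{if } i=1,\\ (3r^{n-i})^{f_i}+i&\text{if } 2\le i\le n-1.\end{cases}$$}

Section \ref{D} is devoted to lower bounds. They involve the numbers
$$g_i=\max\{2^a3^b\mid a,b\ge0,\ 2a+3b\le i-1\}\ \ge\ 3^{(i-2)/3},$$
which agree with $f_i$ for $i\le4$. For $n\ge i+3$ we construct rings for which $\reg(K^i(S))$ has order at least $r^{(n-i-1)g_i}$. These rings show that the exponent $n-2$ above is optimal for $i=1,2$ and $n\ge4$. The same construction gives ideals generated in degree at most $\delta$ whose regularity has order at least $\delta^{g_{n-1}}$. For comparison, Yap's refinement \cite{Ya} of the Mayr--Meyer ideals \cite{MM} has an exponent of about $2^{n/2}$. We also answer in the negative a question of Hoa and Hyry on extended degrees. We do not determine the true growth rate of the exponents: it lies between $3^{1/3}=1.442\ldots$ and $1.618\ldots$\,. Notation and standard facts are gathered in Section \ref{A}.

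\section{Preliminaries}\label{A}

Unless stated otherwise, modules are finitely generated and graded. Let $\mm=(x_1,\dots,x_n)$. We write $\bg(N)$ and $\ed(N)$ for the infimum and the supremum of the degrees in which a graded module $N$ is non-zero. The minimal number of generators of $M$ is $\mu(M)$, and $\gen(M)=\ed(M/\mm M)$. The Castelnuovo--Mumford regularity is
$$\reg(M)=\max_i\{\ed(H^i_\mm(M))+i\}=\max_i\{\ed(\Tor^R_i(M,k))-i\}.$$
We use the next lemma without further mention.

\begin{lem}[\cite{E}, Corollary 20.19]\label{A1}
If $0\to M_1\to M_2\to M_3\to0$ is exact and $r_j=\reg(M_j)$, then
$$r_1\le\max\{r_2,r_3+1\},\qquad r_2\le\max\{r_1,r_3\},\qquad r_3\le\max\{r_1-1,r_2\}.$$
\end{lem}

By local duality, $K^i(M)$ is the graded $k$-dual of $H^i_\mm(M)$. Suppose that $M$ is finitely generated over a subring $A\subseteq R$ generated by some of the variables. Then its local cohomology is the same over $A$ and over $R$. Hence $\reg(M)$, $K^i(M)$ and $\reg(K^i(M))$ may be computed over either ring.

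\begin{defn}\label{A2}
Let $b,e$ be positive integers. A module $M$ has \emph{type} $(b,e)$ if $M\cong F/U$, where $F$ is free of rank at most $b$ with a basis in degrees between $0$ and $e-1$, and $U$ is generated in degrees at most $e$.
\end{defn}

Equivalently, $\mu(M)\le b$, $\bg(M)\ge0$, $\gen(M)\le e-1$ and $\ed(\Tor_1^R(M,k))\le e$. The last two conditions hold whenever $\reg(M)\le e-1$.

For $0\le j\le n$ consider the Koszul homology module
$$T_j(M)=H_1(x_{j+1},\dots,x_n;M)\cong\Tor^R_1(M,R/(x_{j+1},\dots,x_n)).$$
We say that the variables are \emph{adapted} to $M$ if all $T_j(M)$ have finite length. This holds when $x_n,\dots,x_1$ is an $M$-filter regular sequence, as one sees from the exact sequences
$$T_{j+1}(M)\to T_j(M)\to(0:_{M/(x_{j+2},\dots,x_n)M}x_{j+1})(-1)\to0 .$$
Since $k$ is infinite, it can always be arranged by a linear change of variables.

\begin{lem}\label{A3}
Let $1\le j\le n$, and assume that $T_j(M)$ has finite length. Let $\pp\ne\mm$ be a homogeneous prime containing $x_{j+1},\dots,x_n$. Then $M_\pp$ has projective dimension at most $j-1$.
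\end{lem}

\begin{proof}
We may assume $M_\pp\neq0$. Since $T_j(M)_\pp=0$, the sequence $x_{j+1},\dots,x_n$ is $M_\pp$-regular. Thus $\dept(M_\pp)\ge n-j$, while $\dim R_\pp\le n-1$. Now apply the Auslander--Buchsbaum formula.
\end{proof}

\section{Comparison with the degrees of a presentation}\label{B}

In this section $n\ge2$. Our aim is the following bound.

\begin{thm}\label{B1}
If $M$ has type $(b,e)$, then
$$\reg(M)<(3be)^{f_{n-1}}.$$
In particular, $\reg(I)\le(3\delta)^{f_{n-1}}$ for every homogeneous ideal $I$ generated in degrees at most $\delta$, where $\delta\ge1$.
\end{thm}

We remove the variables one by one, as in Hermann's method \cite{He}. Each step multiplies the number of generators by the degree of the relations. The new degree of the relations, however, will be estimated from the module obtained \emph{two} steps earlier, and this produces the Fibonacci recursion. That one gains by treating two variables together is an idea we owe to Lazard \cite{La}. Three lemmas are needed.

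\begin{lem}\label{B2}
Let $M$ have type $(b,e)$, and assume that $T_1(M)$ has finite length. There is an exact sequence $0\to G\to M\to M'\to0$ with $G$ free such that:
\begin{itemize}
\item[(i)] over $k[x_2,\dots,x_n]$, the module $M'$ is generated by at most $be$ elements, of degrees between $0$ and $e-1$;
\item[(ii)] $T_j(M')\cong T_j(M)$ for all $j\ge1$;
\item[(iii)] $\reg(M')\le\reg(M)\le\max\{e-1,\reg(M')\}$;
\item[(iv)] $H^i_\mm(M')\cong H^i_\mm(M)$ for $i\le n-2$, and $M'=M$ if $\dim M<n$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\pp=(x_2,\dots,x_n)$. The $k[x_1]$-module $M/\pp M$ has type $(b,e)$. It is therefore the direct sum of a free module and of at most $b$ modules $(k[x_1]/(x_1^c))(-a)$ with $a\ge0$ and $a+c\le e$. Lifting a homogeneous basis of the free summand gives a map $G\to M$, where $G$ is $R$-free and $\gen(G)\le\gen(M)$. Let $M'$ be its cokernel. Then $M'/\pp M'$ is the sum of the torsion summands, and (i) follows from the graded Nakayama lemma.

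By Lemma \ref{A3}, $M_\pp$ is free. The map $G_\pp\to M_\pp$ is bijective modulo $\pp R_\pp$, so it is bijective. For $j\ge1$ consider
$$G/(x_{j+1},\dots,x_n)G\longrightarrow M/(x_{j+1},\dots,x_n)M .$$
This map becomes bijective at $\pp$, and its source embeds in its own localization at $\pp$. Hence it is injective. The case $j=n$ shows that $G\to M$ is injective. Since $T_j(G)=0$, the long exact sequence of Koszul homology now gives (ii).

Part (iii) holds because $\reg(G)\le\gen(M)\le\min\{e-1,\reg(M)\}$. Part (iv) holds because $H^i_\mm(G)=0$ for $i<n$, and because a module of dimension less than $n$ has no non-zero free submodule.
\end{proof}

Put $\qq=(x_3,\dots,x_n)$ and $\bar R=R/\qq=k[x_1,x_2]$. The next lemma is a version of Bourbaki's exact sequence (\cite{Bo}, Chapter VII, \S4.9) which keeps track of degrees and of the line defined by $\qq$.

\begin{lem}\label{B3}
Let $M=F/U$ be as in Definition \ref{A2}, with $U$ of rank $\rho\ge1$. Assume that $T_2(M)$ has finite length. Then there are an integer $0\le c\le be$, an ideal $J$ generated by forms of degree $c$, and an exact sequence
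$$0\to R(-e)^{\rho-1}\to U_{\ge e}\to J(c-e)\to0$$
which remains exact after tensoring with $\bar R$. If $c=0$, then $J=R$. If $c>0$, then $J_c$ contains forms $\alpha,\beta$ whose images in $\bar R$ form a regular sequence.
\end{lem}

\begin{proof}
The module $V=U_{\ge e}$ is generated by $U_e$ and defines the same sheaf on $\mathbb P^{n-1}$ as $U$. Let $L$ be the line defined by $\qq$. By Lemma \ref{A3}, this sheaf is locally free of rank $\rho$ at every point of $L$. The $(\rho-1)$-tuples of elements of $U_e$ that are linearly dependent at a given geometric point of $L$ have codimension at least $2$ among all tuples. As $\dim L=1$ and $k$ is infinite, some $u_1,\dots,u_{\rho-1}\in U_e$ are independent at all points of $L$. They generate a submodule $G\cong R(-e)^{\rho-1}$. The quotient $Q=V/G$ has rank one and is locally free along $L$. Independence at the generic point of $L$ shows that $G/\qq G\to V/\qq V$ is injective.

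We claim that $Q$ is torsion-free. The support of its torsion submodule misses $L$. Since every hypersurface meets $L$, this submodule vanishes at all primes of height one. So if $v\in V$ maps to a torsion element, then $v\in G_\pp$ for all primes $\pp$ of height one. As $G$ is free, $v\in G$. This proves the claim.

Choose $\rho$ coordinates of $F$ for which the corresponding minor of the matrix $(u_1,\dots,u_{\rho-1},v)$ does not vanish for all $v\in V$. This minor defines a non-zero, hence injective, map $Q\to R$. It sends the elements of $U_e$ to forms of one common degree, which is at most $\rho e\le be$. Divide these forms by their greatest common divisor. We get $Q\cong J(c-e)$, where $J$ is generated in a degree $c\le be$ and lies in no prime of height one.

At each point of $L$ the ideal $J$ is locally principal, so it is locally the unit ideal. Thus $\bar R/J\bar R$ has finite length. If $c>0$, two general elements $\alpha,\beta\in J_c$ have the required property.
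\end{proof}

The following estimate is the key point. Note that it does not depend on $n$.

\begin{lem}\label{B4}
Let $M$ have type $(b,e)$, and let $j\in\{1,2\}$. If $T_j(M)$ has finite length, then $\ed(T_j(M))\le3be-2$.
\end{lem}

\begin{proof}
Let $j=2$. We may assume $U\ne0$, and we keep the notation of Lemma \ref{B3}. The module $T_2(M)$ is the kernel of $U/\qq U\to F/\qq F$, so it is contained in $H^0_\mm(U/\qq U)$. In degrees greater than $e$ the module $U/\qq U$ coincides with $U_{\ge e}/\qq U_{\ge e}$. By Lemma \ref{B3}, and because $H^0_\mm(\bar R)=0$, we obtain injections
\begin{equation}\label{EB1}
T_2(M)_t\hookrightarrow H^0_\mm(J/\qq J)_{t+c-e}\qquad(t>e).
\end{equation}
If $c=0$, the right side vanishes, and $\ed(T_2(M))\le e\le 3be-2$.

Let $c>0$. The module $J/(\qq J+(\alpha,\beta))$ is generated in degree $c$ over $\bar R/(\alpha,\beta)\bar R$, and this ring vanishes in degrees greater than $2c-2$. Hence every homogeneous element of $J/\qq J$ of degree greater than $3c-2$ has the form $u[\alpha]+v[\beta]$ with $u,v\in\bar R$. Suppose that such an element lies in $H^0_\mm(J/\qq J)$. Then its image in $\bar R$ is zero, so $(u,v)=w(\bar\beta,-\bar\alpha)$ for some $w\in\bar R$. The element therefore equals $w[\beta\alpha-\alpha\beta]=0$. Thus $\ed(H^0_\mm(J/\qq J))\le3c-2$, and (\ref{EB1}) gives
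$$\ed(T_2(M))\le\max\{e,\ 2c+e-2\}\le3be-2 .$$

For $j=1$, regard $M$ as a module over $k[x_0,x_1,\dots,x_n]$ with $x_0M=0$. It still has type $(b,e)$. Over this ring the case just proved bounds $H_1(x_2,\dots,x_n;M)=T_1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B1}]
Choose the variables adapted to $M$. Put $R_j=k[x_{j+1},\dots,x_n]$ and $\sigma=3be$, and define
$$(b_0,e_0)=(b,e),\qquad (b_j,e_j)=\big(\tfrac13\sigma^{f_{j+1}},\ \sigma^{f_j}\big)\quad(j\ge1).$$
Then
$$e_j\le e_{j+1},\qquad b_{j+1}=b_je_j,\qquad e_{j+2}=3b_je_j\qquad(j\ge0).$$
We construct $R_j$-modules $M_j$ of type $(b_j,e_j)$, for $0\le j\le n-1$, such that
\begin{equation}\label{EB2}
H_1(x_{l+1},\dots,x_n;M_j)\cong T_l(M)\qquad\text{for all } l\ge j.
\end{equation}

Let $M_0=M$. Suppose that $M_0,\dots,M_j$ have been constructed, where $j\le n-2$. By (\ref{EB2}) we can apply Lemma \ref{B2} to the $R_j$-module $M_j$. Let $M_{j+1}$ be $M_j'$, regarded as an $R_{j+1}$-module. It satisfies (\ref{EB2}). It is generated by at most $b_je_j=b_{j+1}$ elements of degrees between $0$ and $e_j-1$. Moreover
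$$\Tor_1^{R_{j+1}}(M_{j+1},k)\cong T_{j+1}(M),$$
so it remains to check that $\ed(T_{j+1}(M))\le e_{j+1}$. For $j=0$ this follows from Lemma \ref{B4}, since $e_1=3be$. For $j\ge1$, (\ref{EB2}) identifies $T_{j+1}(M)$ with the module $T_2(M_{j-1})$ formed over $R_{j-1}=k[x_j,\dots,x_n]$. Lemma \ref{B4} then gives
$$\ed(T_{j+1}(M))\le3b_{j-1}e_{j-1}=e_{j+1}.$$
This completes the construction.

The ring $R_{n-1}$ has one variable, so $\reg(M_{n-1})\le e_{n-1}-1$. By Lemma \ref{B2} (iii) and descending induction, $\reg(M_j)\le e_{n-1}-1$ for all $j$. The case $j=0$ is the first assertion. The second follows because $R/I$ has type $(1,\delta)$.
\end{proof}

\section{Regularity of a module and of its deficiency modules}\label{C}

We come to the main result. Its exponents depend on the cohomological index, and not on the dimension of the module.

\begin{thm}\label{C1}
Let $M\ne0$ be a module of dimension $d$, and let $e=\reg(M)-\bg(M)+1$. For $1\le j\le n-1$ put
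$$s_j=\mu(M)\,e\binom{e+n-j-2}{n-j-1}\ \le\ \mu(M)\,e^{n-j}.$$
Then:
\begin{itemize}
\item[(i)] $\reg(K^1(M))\le3s_2-\reg(M)$ if $n\ge3$;
\item[(ii)] $\reg(K^i(M))\le(3s_i)^{f_i}+i-\reg(M)$ for $1\le i\le n-1$;
\item[(iii)] $\reg(K^d(M))\le(3s_{d-1})^{f_{d-1}}+d-\reg(M)$ if $d\ge2$.
\end{itemize}
\end{thm}

We will reduce to a ring with few variables and then use the following lemma. Its bounds do not involve the higher Betti numbers, which can be much larger than $be$.

\begin{lem}\label{C2}
Let $A$ be a polynomial ring in $j+1\ge2$ variables, let $N$ be an $A$-module of type $(b,e)$, and put $\theta=(3be)^{f_j}$. Then
$$\reg(\Hom_A(N,A))\le\theta-e+1,\qquad\reg(\Ext_A^1(N,A))\le\theta-e .$$
If $j=2$ and $\dept(N)>0$, then also $\reg(\Ext^2_A(N,A))\le\theta-e-2$.
\end{lem}

\begin{proof}
The assertions are clear if $N$ is free, so assume that it is not. Let $F_\bullet$ be the minimal free resolution of $N$, and write $(-)^*=\Hom_A(-,A)$. Let $U$ be the image of $F_1\to F_0$, and let $W$ be the image of $F_0^*\to F_1^*$. These two modules have the same rank $\rho$, and $1\le\rho\le b$.

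\medskip
\noindent{\it CLAIM 1.} $\reg(W)\le\theta-e$.

The module $F_1$ has a basis in degrees between $1$ and $e$. The projection of $F_1^*$ onto $\rho$ suitable coordinates is injective on $W$. Hence $W(-e)$ embeds in a free module $F'$ of rank $\rho$ with a basis in degrees between $0$ and $e-1$. Since $W(-e)$ is generated in degrees at most $e$, the quotient $F'/W(-e)$ has type $(b,e)$. Theorem \ref{B1} gives $\reg(W(-e))\le\theta$.

\medskip
\noindent{\it CLAIM 2.} $\reg(U^*)\le\theta-e$.

Choose the variables adapted to $N$ and apply Lemma \ref{B3}. If $V\subseteq U$ is a submodule such that $U/V$ has codimension at least $2$, then $U^*\cong V^*$. For $c=0$ take $V=U_{\ge e}\cong A(-e)^\rho$, which gives $\reg(U^*)=-e$.

For $c>0$ let $V$ be the preimage of $(\alpha,\beta)(c-e)$ in $U_{\ge e}$. The forms $\alpha,\beta$ are coprime, so $U/V$ has codimension at least $2$. The Koszul resolution of $(\alpha,\beta)$ yields a resolution
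$$0\to A(-e-c)\to A(-e)^{\rho+1}\to V\to0 .$$
Dualizing, we get an exact sequence
$$0\to U^*\to A(e)^{\rho+1}\to\af(e+c)\to0,$$
where $\af$ is an ideal generated by forms of degree $c\le be$. By Theorem \ref{B1}, $\reg(\af)\le\theta$. Hence $\reg(U^*)\le\max\{-e,\ \theta-e-c+1\}\le\theta-e$.

\medskip
Since $U^*$ is the kernel of $F_1^*\to F_2^*$, there are exact sequences
$$0\to N^*\to F_0^*\to W\to0,\qquad 0\to W\to U^*\to\Ext^1_A(N,A)\to0 .$$
Also $\reg(F_l^*)\le-l$ for all $l$, and $\theta\ge e$. The first two bounds now follow from the claims. If $j=2$ and $\dept(N)>0$, then $F_3=0$. The last bound then follows from Claim 2 and the exact sequence
$$0\to U^*\to F_1^*\to F_2^*\to\Ext^2_A(N,A)\to0 .$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{C1}]
The sum $\reg(K^i(M))+\reg(M)$ is unchanged by a shift of $M$. So we may assume that $\bg(M)=0$ and $\reg(M)=e-1$.

Fix $1\le j\le n-1$, choose the variables adapted to $M$, and apply Lemma \ref{B2} successively $n-j-1$ times. By part (ii) of that lemma the variables stay adapted. We obtain a finitely generated module $N$ over $A=k[x_{n-j},\dots,x_n]$. It is a quotient of $M$ as an $A$-module, and
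\begin{equation}\label{EC1}
\reg(N)\le e-1,\qquad K^i(N)\cong K^i(M)\quad\text{for } i\le j .
\end{equation}
The isomorphisms are $A$-linear, so they preserve the regularity. If $j=d-1$, then $N=M$.

Let $\mathfrak n=(x_{n-j},\dots,x_n)A$. The space $N/\mathfrak nN$ is a quotient of $M/\mathfrak nM$ and vanishes in degrees at least $e$. The module $M/\mathfrak nM$ is generated over $k[x_1,\dots,x_{n-j-1}]$ by $\mu(M)$ elements of non-negative degrees. Counting the monomials of degree at most $e-1$, we see that $N$ has at most $s_j/e$ generators. Thus $N$ has type $(s_j/e,\,e)$, and Lemma \ref{C2} applies with $\theta=(3s_j)^{f_j}$.

For (ii) take $j=i$. Then $K^i(M)\cong\Ext^1_A(N,A)(-i-1)$ has regularity at most $\theta+i-(e-1)$.

For (iii) take $j=d-1$. Then $K^d(M)\cong\Hom_A(N,A)(-d)$ has regularity at most $\theta+d-(e-1)$.

For (i) take $j=2$ and replace $N$ by $N/H^0_{\mathfrak n}(N)$. This does not change $K^1(N)$, and it increases neither $\reg(N)$ nor $\mu(N)$. Then $K^1(M)\cong\Ext^2_A(N,A)(-3)$ has regularity at most $3s_2-(e-1)$.
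\end{proof}

For $M=R/I$ one has $\mu(M)=1$ and $e=\reg(I)$. This gives the result stated in the Introduction.

\begin{cor}\label{C3}
Let $n\ge3$, let $I\subset R$ be a homogeneous ideal with $r=\reg(I)\ge2$, and let $S=R/I$. Then
$$\reg(K^i(S))<\begin{cases}3r^{n-2}&\text{if } i=1,\\ (3r^{n-i})^{f_i}+i&\text{if } 2\le i\le n-1.\end{cases}$$
\end{cor}

To compare with (\ref{ECHH}), we truncate the module as is done in \cite{CHH}.

\begin{cor}\label{C4}
Let $d=\dim M\ge2$ and $\bar r=\reg(M/H^0_\mm(M))$. For $2\le i\le d$ we have
$$\reg(K^i(M))\le\big(3P_M(\bar r)\big)^{f_{\min\{i,d-1\}}}+i-\bar r .$$
\end{cor}

\begin{proof}
Let $N=(M/H^0_\mm(M))_{\ge\bar r}$. Then $\bg(N)=\reg(N)=\bar r$, and $K^i(N)\cong K^i(M)$ for $i\ge2$. All local cohomology of $M/H^0_\mm(M)$ vanishes in degree $\bar r$, so $\mu(N)=\dim_kN_{\bar r}=P_M(\bar r)$. Apply Theorem \ref{C1} to $N$. Here $e=1$ and $s_j=P_M(\bar r)$ for all $j$.
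\end{proof}

This bound is smaller than (\ref{ECHH}) whenever $d\ge3$. Indeed, the maximum in (\ref{ECHH}) is then at least $2$, and $f_{d-1}\le2^{d-3}$.

\section{Examples}\label{D}

We now show that exponential growth of the exponents cannot be avoided. The numbers $g_i$ were defined in the Introduction. The first values are:
$$\begin{array}{c|cccccccc} i&1&2&3&4&5&6&7&8\\ \hline f_i&1&1&2&3&5&8&13&21\\ g_i&1&1&2&3&4&6&9&12\end{array}$$

\begin{thm}\label{D1}
Let $i\ge1$ and $n\ge i+3$. There is $\gamma>0$, depending only on $n$ and $i$, with the following property. For every sufficiently large $r$ there is a ring $S=R/I$ of dimension $i+1$ with $\reg(I)=r$ and
$$\min\{\reg(K^i(S)),\ \reg(K^{i+1}(S))\}\ge\gamma\,r^{(n-i-1)g_i}.$$
\end{thm}

The case $i=1$ shows that, for $n\ge4$, the exponent $n-2$ in Corollary \ref{C3} is optimal for both $K^1$ and $K^2$. For $K^3$ and $n\ge6$ the best exponent lies between $2n-8$ and $2n-6$. For $K^4$ and $n\ge7$ it lies between $3n-15$ and $3n-12$.

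The construction follows the principle of Mayr and Meyer \cite{MM}: with new variables, a relation of high degree can be simulated by relations of low degree. Yap \cite{Ya} needs about two variables to square an exponent. We will cube it with three, using a chain of powers like the one in the standard example for the effective Nullstellensatz (see \cite{Ko}).

We first work with ungraded modules over a polynomial ring $\Lambda$. A \emph{pattern} $Q$ over $\Lambda$ consists of finitely many generators and finitely many relations of two kinds:
\begin{itemize}
\item \emph{linear relations}, whose coefficients are polynomials of degree at most one;
\item \emph{power relations} $q=v^\nu p$, where $p,q$ are generators, $v$ is a variable and $\nu$ is a symbol.
\end{itemize}
Substituting a positive integer for $\nu$ gives a $\Lambda$-module $Q(\nu)$. Suppose that the coefficients of a finite presentation are fixed polynomials in the variables and their $\nu$-th powers. Then it can be rewritten as a pattern without changing the modules: one repeatedly introduces new generators $p'$ with $p'=vp$ or $p'=v^\nu p$.

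\begin{lem}\label{D2}
Let $Q$ be a pattern over $\Lambda$, and let $c\in\{2,3\}$. There is a pattern $Q'$ over $\Lambda'=\Lambda[z_1,\dots,z_c]$ whose generators include those of $Q$ and which has the following property. For every $\nu\ge1$, the inclusion of the generators induces an injective $\Lambda'$-linear map
$$Q(\nu^c)\longrightarrow Q'(\nu),$$
where $z_1,\dots,z_c$ act on $Q(\nu^c)$ as zero.
\end{lem}

\begin{proof}
Let $v$ be a variable of $\Lambda$. Put $w=z_1^{2\nu}$ and $w'=z_1^\nu z_c^\nu$. Let $W_v$ be the quotient of $\Lambda'$ by the ideal generated by
$$z_1w,\ \dots,\ z_cw,\qquad z_2-v^\nu z_1,\qquad\text{and, if $c=3$,}\quad z_1^\nu z_3-z_1z_2^\nu .$$
In $W_v$ we have $z_2^\nu=v^{\nu^2}z_1^\nu$. If $c=3$, it follows that $z_1^\nu(z_3-v^{\nu^2}z_1)=0$. In both cases
\begin{equation}\label{ED1}
w'=v^{\nu^c}w\quad\text{in } W_v .
\end{equation}

We claim that the annihilator of $w\in W_v$ is exactly $(z_1,\dots,z_c)$. Let $h\in\Lambda$ satisfy $hw=0$. The defining relations are homogeneous in the $z_l$, and the relations $z_lw$ have degree $2\nu+1$. Hence $hz_1^{2\nu}$ lies in the ideal generated by the binomial relations. These vanish under the substitution $z_1=1$, $z_2=v^\nu$, $z_3=v^{\nu^2}$. So $h=0$, as claimed.

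Write the power relations of $Q$ as $q_\tau=v_\tau^\nu p_\tau$. As generators of $Q'$ take those of $Q$ and one new generator $\varepsilon_\tau$ for each $\tau$. Impose the following relations:
\begin{itemize}
\item the linear relations of $Q$, and $z_lp=0$ for all $l$ and all generators $p$ of $Q$;
\item the defining relations of $W_{v_\tau}$, multiplied by $\varepsilon_\tau$;
\item $p_\tau=w\varepsilon_\tau$ and $q_\tau=w'\varepsilon_\tau$.
\end{itemize}
This presentation can be rewritten as a pattern. By (\ref{ED1}), the relation $q_\tau=w'\varepsilon_\tau$ is equivalent, modulo the others, to $q_\tau=v_\tau^{\nu^c}p_\tau$. Therefore
$$Q'(\nu)\cong\Big(Q(\nu^c)\oplus\bigoplus_\tau W_{v_\tau}\varepsilon_\tau\Big)\Big/\sum_\tau\Lambda'(p_\tau-w\varepsilon_\tau).$$
Suppose that $\sum_\tau h_\tau(p_\tau-w\varepsilon_\tau)$ lies in the summand $Q(\nu^c)$. By the claim, every $h_\tau$ lies in $(z_1,\dots,z_c)$, and so the sum is zero. This proves the injectivity.
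\end{proof}

\begin{prop}\label{D3}
Let $i\ge1$, and let $A$ be a polynomial ring in $i+1$ variables with maximal homogeneous ideal $\mathfrak n$. There is a positive integer $C$, depending only on $i$, with the following property. Let $e,\lambda$ be positive integers, and put $D=(e\lambda)^{g_i}$. Then there are integers $1\le b\le B\le C\lambda$ and exact sequences of graded modules
$$A(-e)^B\to A^b\to E\to0,\qquad 0\to A(-e)^b\xrightarrow{\ \psi\ }A^B\to M\to0$$
such that $H^0_{\mathfrak n}(E)_{D-1}\ne0$ and $\Ext^1_A(M,A)\cong E(e)$. Moreover $\reg(M)=e-1$ and $\reg(K^i(M))\ge D-e+i$. If $D>e$, then also $\reg(K^{i+1}(M))\ge D-e+i+2$.
\end{prop}

\begin{proof}
Write $A=k[x,y,z_1,\dots,z_{i-1}]$. Start with the pattern over $k[x]$ that has generators $p,q$ and relations $q=x^\nu p$ and $q=0$. Apply Lemma \ref{D2} once for each prime factor of $g_i$, counted with multiplicity. This uses at most $i-1$ new variables, and we let the unused $z_l$ act as zero. We obtain a pattern $Q$ over $k[x,z_1,\dots,z_{i-1}]$ such that the annihilator of $p$ in $Q(e\lambda)$ is $(x^D,z_1,\dots,z_{i-1})$. We may include the relations $z_lp=0$ in the pattern.

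Using new generators, split each power relation into a chain of $\lambda$ relations $p_l=v^ep_{l-1}$. This presents $Q(e\lambda)$ by at most $C_0\lambda$ relations of degree at most $e$, where $C_0$ depends only on $i$. Give all generators degree $0$ and homogenize each relation with $y$. The result is a graded $A$-module $E_0$ with $E_0/(y-1)E_0=Q(e\lambda)$. A homogeneous element of $E_0$ vanishes in this quotient if and only if a power of $y$ kills it. Since $z_lp=0$ in $E_0$, we get $Ap\cong k[x,y]/\af$, where
$$x^Dy^a\in\af\subseteq(x^D)\qquad\text{for some } a\ge0 .$$

Choose $\xi\in k\setminus\{0,1\}$. Let $E_0',p',\af'$ be obtained from $E_0,p,\af$ by the substitution $x\mapsto x+y$, $y\mapsto x+\xi y$. In
$$E_1=(E_0\oplus E_0')/A(p-p')$$
the element $p$ generates a copy of $k[x,y]/(\af+\af')$. The ideal $\af+\af'$ contains two coprime forms and lies in $(x,y)^D$. Hence $H^0_{\mathfrak n}(E_1)_{D-1}\ne0$.

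Next, replace each relation $u$ of $E_1$ that has degree less than $e$ by the $i+1$ relations $v^{e-\deg u}u$, where $v$ runs through the variables. The new module $E_2$ maps onto $E_1$ with a kernel of finite length, so $H^0_{\mathfrak n}(E_2)_{D-1}\ne0$. Finally, choose a maximal $A$-linearly independent subset of the generators of $E_2$, and let $E$ be the quotient of $E_2$ by its span. Then $E$ is a torsion module, and $H^0_{\mathfrak n}(E_2)$ embeds in $E$. It has a presentation $A(-e)^B\to A^b$ with
$$1\le b\le B\le(i+1)(2C_0\lambda+1)\le C\lambda,\qquad\text{where } C=(i+1)(2C_0+1).$$

Let $\psi$ be the transpose of this presentation, twisted by $-e$, and let $M$ be its cokernel. Since $\Hom_A(E,A)=0$, the map $\psi$ is injective. Hence $\reg(M)=e-1$ and $\Ext^1_A(M,A)\cong E(e)$. It follows that $K^i(M)\cong E(e-i-1)$ has regularity at least $D-e+i$. The exact sequence
$$0\to\Hom_A(M,A)\to A^B\to A(e)^b\to E(e)\to0$$
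gives $D-1-e\le\max\{-1,\ \reg(\Hom_A(M,A))-2\}$. For $D>e$ this proves the last assertion.
\end{proof}

To pass from modules to rings, we place $M$ inside a thickening of a linear space. Ullery \cite{Ul} used such thickenings to turn modules into ideals of high regularity.

\begin{proof}[Proof of Theorem \ref{D1}]
Let $h=n-i-1\ge2$, and write $R=A[t_1,\dots,t_h]$. With $C$ as in Proposition \ref{D3}, put
$$e=\Big\lfloor\frac r{Ch+1}\Big\rfloor,\qquad a=r-e\ge Che,\qquad\lambda=e^{h-1}.$$
We take $r$ so large that $e\ge2$. Let $M$ and the $B\times b$ matrix $\psi$ be as in that proposition. Then $D=e^{hg_i}>e$.

The number of monomials of degree $a$ in $t_1,\dots,t_h$ is at least $(a/h)^{h-1}\ge C\lambda\ge B$. Choose $B$ distinct ones, $m_1,\dots,m_B$, and put
$$I=(t_1,\dots,t_h)^{a+1}+\Big(\sum_{j=1}^B\psi_{jl}\,m_j\ \Big|\ 1\le l\le b\Big).$$
As an $A$-module, $S=R/I$ is the direct sum of $M(-a)$ and a non-zero free module with a basis in degrees at most $a$. Hence $\dim S=i+1$ and $\reg(S)=a+e-1$, so that $\reg(I)=r$. Furthermore $K^j(M)(a)$ is a direct summand of $K^j(S)$ over $A$. For $j=i$ and $j=i+1$, Proposition \ref{D3} gives
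$$\reg(K^j(S))\ge D-e+i-a=e^{hg_i}-r+i .$$
Since $hg_i\ge2$ and $e$ grows linearly with $r$, the theorem follows.
\end{proof}

The same modules show how far Theorem \ref{B1} can be from the truth.

\begin{cor}\label{D4}
Let $n\ge4$. Denote by $\varrho(n,\delta)$ the largest regularity of a homogeneous ideal of $R$ generated in degrees at most $\delta$. There is $\gamma>0$, depending only on $n$, such that for all large $\delta$
$$\gamma\,\delta^{g_{n-1}}\le\varrho(n,\delta)\le(3\delta)^{f_{n-1}}.$$
In particular, $\varrho(4,\delta)$ has exact order $\delta^2$, and $\varrho(5,\delta)$ has exact order $\delta^3$.
\end{cor}

\begin{proof}
The upper bound is Theorem \ref{B1}. For the lower bound apply Proposition \ref{D3} with $A=R$, $\lambda=1$ and $e=\lfloor\delta/C\rfloor\ge2$. Then $E=R^b/U$, where $U=U_{\ge e}$ and $\reg(U)\ge D=e^{g_{n-1}}>e$. After a change of variables, Lemma \ref{B3} gives an ideal $J$ generated in a degree $c\le be\le\delta$ such that
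$$\reg(U)\le\max\{e,\ \reg(J)-c+e\}.$$
Thus $\reg(J)\ge e^{g_{n-1}}-e$, and $g_{n-1}\ge2$.
\end{proof}

For $n\le6$, lower bounds of this order were already known (see \cite{Ca} and \cite{CF}).

\begin{rem}\label{D5}
Take $e=1$ in Proposition \ref{D3}. Then $\bg(M)=\reg(M)=0$ and $\dept(M)=i$. The module $K^i(M)$ has depth zero, so $M$ is not Cohen--Macaulay and $\dim M=i+1$. Moreover
$$P_M(0)=\dim_kM_0\le C\lambda,\qquad\reg(K^i(M))\ge\lambda^{g_i}.$$
This has two consequences.

(i) The exponent $f_i$ in Corollary \ref{C4} is optimal for $i=2,3,4$.

(ii) Hoa and Hyry proved (\cite{HH}, Theorem 9) that
$$\reg(K^i(M))\le d\,[\hdeg(M)-\deg(M)]-\bg(M)+i,$$
where $\hdeg$ is the homological degree. They asked whether $\hdeg$ may be replaced by an arbitrary extended degree (\cite{HH}, Remark 13). The answer is no.

Gunston (\cite{Gu}, Section 3.1; see also \cite{Na}, Section 4) constructed an extended degree $\bdeg$ with the following two properties. First,
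$$\bdeg(N)=\bdeg(N/H^0_{\mathfrak n}(N))+\dim_kH^0_{\mathfrak n}(N).$$
Second, $\bdeg(N)=\bdeg(N/xN)$ if $\dept(N)>0$ and $x$ is a generic linear form. By induction on the dimension, these imply that $\bdeg(N)=\dim_kN_0$ whenever $\bg(N)=\reg(N)=0$. So the modules above satisfy $\bdeg(M)\le C\lambda$, whereas $\reg(K^i(M))\ge\lambda^2$ for $i\ge3$.
\end{rem}

\end{document}
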